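\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[numbers]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\poly}{poly}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\hH}{\widehat H}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Polynomial Time Shadow Tomography with Near Fourth Root\\ Dependence on the Number of Qubits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the estimation of $M$ measurement probabilities of an unknown $q$-qubit state when both the number of copies and the running time are limited. The measurements are arbitrary and are given by circuits. For every fixed $\kappa>0$, we construct an algorithm that estimates all $M$ probabilities to accuracy $\eps$ in time polynomial in $M$, $q$, $1/\eps$ and the circuit size, and that uses $(q/\eps^2)^{1/4+\kappa}\eps^{-2}$ copies up to logarithmic factors. Earlier polynomial time methods for general measurements use order $\sqrt M$ copies. The dependence on $q$ is also below the $\sqrt q$ of the best method based on multiplicative weights, which takes exponential time. In place of a classical model of the state, the algorithm uses pilot estimates for a random sample of observables to limit the damage caused by later measurements. The same construction gives a quantum memory, built from $O(q^{1/4+\kappa})$ copies, that predicts any prescribed number of random measurements to a fixed accuracy.
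\end{abstract}

\section{Introduction}

Quantum devices now prepare states whose full description is too large to estimate or even to store. Interest usually centers on a list of properties of such a state. Classically, a sample of size $O(\eps^{-2}\log M)$ estimates $M$ bounded means, and the computation consists of $M$ averages. A quantum sample is altered by each measurement, so it cannot simply be read $M$ times. A useful method must control this disturbance at a computational cost that does not grow with the dimension of the state space.

The statistical side of the problem is known as shadow tomography. Given measurement operators $E_1,\ldots,E_M$ and copies of a $q$-qubit state $\rho$, one must estimate every $\Tr(E_j\rho)$ to within $\eps$. Aaronson \cite{Aar18} showed that $\poly(q,\log M,1/\eps)$ copies suffice. This line of work was continued in \cite{AR19,BO21}, and Chen, O'Donnell, Pelecanos and Wright \cite{COPW26} reached $O(\sqrt q\,\eps^{-3}\log M)$ copies. These methods maintain a classical hypothesis matrix of dimension $2^q$. The dependence on $q$ was recently removed by Jeronimo, Huang and Liu \cite{JHL26}, who use $O(\eps^{-2}\log^2M)$ copies, and independently by Grewal, Pelecanos, Spilecki, Tang and Wright \cite{GPSTW26}. Their measurements come from a minimax argument, and no efficient implementation is known.

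The computational side is less well understood. For general measurements, the polynomial time methods of Sinha \cite{Sin25} and of \cite{COPW26} measure the observables weakly, one after another, and use order $\sqrt M\eps^{-2}$ copies up to a logarithm. Better bounds hold for structured observables \cite{HKP20,KGKB25}. It has been asked whether few copies and polynomial time are compatible in general. The question arises, for instance, in the study of quantum backpropagation \cite{Abb23}. We show that they are. For every fixed $\kappa\in(0,1/12]$, Theorem \ref{thm:main} gives a polynomial time algorithm with failure probability $\delta$ that uses
\[
O_\kappa\Bigl((q/\eps^2)^{1/4+\kappa}\,\eps^{-2}\,\Lambda^5\log(\Lambda/\delta)\Bigr)
\quad\text{copies, where }\Lambda=\log(2M/\eps).
\]

The method divides the copies into a pilot sample and a number of small working blocks. The pilot estimates the means of $k$ randomly chosen observables. These estimates define a Hamiltonian whose low energy states agree with $\rho$ on the chosen observables. We modify all later measurements so that they keep each block at low energy. The blocks may move far from their initial state, but by uniform convergence they still agree with $\rho$ on most observables. At fixed accuracy, this needs $k$ of order $q$.

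The pilot must itself estimate $k$ means, and the exponent $1/4$ comes from this step. We show that a weakly measured block stays close to a subspace of small dimension that does not depend on the pilot. Uniform convergence is then needed only on that subspace, and the pilot can be run recursively with $k^{1/4+\kappa}$ copies. Finally, we pass from average to uniform accuracy by repeatedly estimating and subtracting soft thresholded residuals.

Several ingredients have precedents. Aaronson \cite{Aar07} proved that a state which fits a random sample of measurements predicts most others. Restoring a measured state to an accepting subspace goes back to Marriott and Watrous \cite{MW05}. The state repair of Chiesa, Ma, Spooner and Zhandry \cite{CMSZ21} preserves a success probability up to a small loss at each use, and our slowly rising energy cap plays the same role. Compressing a Hamiltonian to a subspace is the mechanism of Zeno dynamics \cite{FP02}. The unfiltered form of our weak measurement follows the approach of \cite{Sin25,COPW26}. The recent preprint \cite{One26} also addresses polynomial time shadow tomography. The part of it known to us concerns Pauli observables and measurements on few copies, and we have not compared its other results with ours.

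Section \ref{sec:background} fixes notation and the computational model. Section \ref{sec:cap} constructs the capped measurement and bounds its bias. Section \ref{sec:accuracy} derives the guarantees for average error, prediction and uniform error, and Section \ref{sec:discussion} discusses what remains open. The proofs are in Section \ref{sec:proofs}, and the published results that they use are stated in the appendix.

\section{Background and Notation}\label{sec:background}

\subsection{Generic Notation}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix, and $\|\cdot\|_1$ for the trace norm. A contraction is an operator of norm at most one. The relation $A\preceq B$ means that $B-A$ is positive semidefinite, and scalars are identified with multiples of the identity. On a tensor product, $A^{(i)}$ denotes $A$ acting on factor $i$. The soft thresholding function is $S_h(x)=\sign(x)\max\{|x|-h,0\}$. The letter $C$ denotes an absolute constant. Subscripts, as in $C_\gamma$ and $O_\gamma(\cdot)$, list the parameters on which a constant may depend. Running time counts both quantum gates and classical operations.

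\subsection{General Measurement Framework}

Let $\rho$ be an unknown state on $q$ qubits, let $0\preceq E_j\preceq I$, and put $f_j=\Tr(E_j\rho)$ for $j=1,\ldots,M$.

\begin{condition}\label{con:circuit}
Each $E_j$ is given by a unitary circuit of at most $G$ gates, acting on the $q$ qubits and on ancillas initialized to zero. On every input state $\rho$, a designated output qubit reads $1$ with probability $\Tr(E_j\rho)$.
\end{condition}

We use these circuits, their inverses and their controlled versions only as subroutines.

The intermediate results concern a more general object. A \emph{family} consists of a distribution $\mu$ on a finite set $\Xi$ and Hermitian contractions $\{O_\xi\}_{\xi\in\Xi}$ on $p$ qubits. For an unknown $p$-qubit state $\sigma$, its mean function is
\[
y(\xi)=\Tr(\sigma O_\xi).
\]
A \emph{list} of length $m$ is a family in which $\mu$ is uniform on $\{1,\ldots,m\}$. A unitary $W$ is a block encoding of $A$, with normalization $a$ and error $\beta$, if $\|A-a(\langle0|\otimes I)W(|0\rangle\otimes I)\|\le\beta$.

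\begin{condition}\label{con:family}
For some $\Gamma\ge p$, the distribution $\mu$ can be sampled in time $\poly(\Gamma)$. Given $\xi$ and $\beta$, a block encoding of $O_\xi$ with normalization one and error $\beta$ can be constructed and applied in time $\poly(\Gamma,1/\beta)$.
\end{condition}

\section{Measurement under an Energy Cap}\label{sec:cap}

Fix a family and a constant $\gamma\in(0,1/4]$. A \emph{block} consists of $b=\lceil1/\gamma\rceil$ copies of $\sigma$, and its initial state is $\omega=\sigma^{\otimes b}$. On one block, define
\[
A_\xi=\frac1b\sum_{i=1}^bO_\xi^{(i)},\qquad
H=\EE_{\xi\sim\mu}\bigl(A_\xi-y(\xi)\bigr)^2 .
\]
Then $0\preceq H\preceq4$ and $\Tr\omega(A_\xi-y(\xi))^2\le1/b\le\gamma$ for every $\xi$. For every state $\tau$ of a block,
\begin{equation}\label{eq:energy}
\EE_{\xi\sim\mu}\bigl(\Tr\tau A_\xi-y(\xi)\bigr)^2\le\Tr\tau H .
\end{equation}
A block therefore remains useful as long as its energy under $H$ is small.

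\subsection{The Pilot Hamiltonian}

The operator $H$ depends on the unknown function $y$, so we replace it by a sample version. Draw $\xi_1',\ldots,\xi_k'$ independently from $\mu$. Using separate copies of $\sigma$, compute estimates $\widehat y_1,\ldots,\widehat y_k\in[-1,1]$, and set
\[
\hH=\frac1k\sum_{i=1}^k\bigl(A_{\xi_i'}-\widehat y_i\bigr)^2 .
\]
Again $0\preceq\hH\preceq4$. The estimates may be dependent and may come from any procedure with the following property.

\begin{condition}\label{con:pilot}
The pilot error $\Delta=k^{-1}\sum_{i=1}^k(\widehat y_i-y(\xi_i'))^2$ satisfies $\EE\Delta\le\gamma$.
\end{condition}

\subsection{The Capped Weak Measurement}

We perform $T$ measurements on $n$ fresh blocks. Put
\[
\theta=\gamma/n,\qquad \ell=\lfloor n^2/\gamma\rfloor,\qquad U=\lceil T/\ell\rceil,\qquad \beta=\gamma^4/T,
\]
and note that $\ell\theta^2\le\gamma$. The steps are divided into $U$ consecutive epochs of at most $\ell$ steps each. The caps are $c_u=\sqrt\gamma\,(1+u/U)$ for $u=0,\ldots,U$.

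For each $u\ge1$, Lemma \ref{lem:sign} supplies a polynomial $\tilde g_u$ of degree $O_\gamma(U\log(2T))$ such that
\[
0\le\tilde g_u\le1\ \text{ on }[-4,4],\qquad
\tilde g_u\ge1-\beta\ \text{ on }[0,c_{u-1}],\qquad
\tilde g_u\le\beta\ \text{ on }[c_u,4].
\]
Let $g_u$ equal $1$ on $[0,c_{u-1}]$, equal $0$ on $[c_u,4]$, and agree with $\tilde g_u$ in between. Then $|g_u-\tilde g_u|\le\beta$ on $[0,4]$.

At step $t$, in epoch $u$, draw a fresh $\xi_t\sim\mu$ and form
\begin{equation}\label{eq:F}
F_t=g_u(\hH)\,A_{\xi_t}\,g_u(\hH),\qquad Q_t=\sum_{i=1}^nF_t^{(i)},
\end{equation}
where the sum runs over blocks. Let $\mathsf Y$ be the Pauli $Y$ matrix. Apply $\exp(-i\theta Q_t\otimes\mathsf Y)$ to the blocks and a new qubit in state $|0\rangle$, and measure that qubit in the basis $|\pm\rangle$. The outcome $z_t\in\{-1,1\}$ has Kraus operators
\[
K_\pm=\bigl(\cos\theta Q_t\pm\sin\theta Q_t\bigr)/\sqrt2 .
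\]
The \emph{unfiltered} procedure has no pilot and takes $F_t=A_{\xi_t}$.

Let $\mathcal F_{t-1}$ be generated by the pilot data and by the pairs $(\xi_s,z_s)$ with $s<t$. We regard $z_t/(2\gamma)$ as an estimator of $y(\xi_t)$, with conditional bias
\[
e_t(\xi)=\frac{1}{2\gamma}\EE[z_t\mid\mathcal F_{t-1},\xi_t=\xi]-y(\xi).
\]

\begin{theorem}\label{thm:bias}
There is a constant $C_\gamma$ for which the following holds. Suppose that one of these three requirements is met.
\begin{itemize}
\item[(a)] The procedure is unfiltered and $T\le\ell$.
\item[(b)] Condition \ref{con:pilot} holds and $k\ge C_\gamma\,p$.
\item[(c)] Condition \ref{con:pilot} holds and $k\ge C_\gamma\,U^2\log(2T)\log(2|\Xi|)$.
\end{itemize}
Then $\EE\,e_t(\xi_t)^2\le C\sqrt\gamma$ for every $t\le T$.
\end{theorem}

\begin{remark}
Without the filter, $n$ blocks support order $n^2$ measurements. Under (b), a single block supports any prescribed number. Under (c), the required pilot size does not involve $p$, and this permits recursion.
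\end{remark}

The procedure just described is an idealization, because it uses the functions $g_u$ exactly.

\begin{lemma}\label{lem:implement}
Fix $\gamma$ and assume Condition \ref{con:family}. Given the pilot data, the procedure can be carried out on $nb$ copies of $\sigma$ in time $\poly(\Gamma,k,n,T)$, with the law of $(\xi_t,z_t)_{t\le T}$ changed by at most $\gamma^4$ in total variation.
\end{lemma}

The outcomes are aggregated linearly. Let $\phi:\Xi\to\RR^m$ satisfy
\begin{equation}\label{eq:phi}
\EE_\mu\,\phi\phi^T=I_m\qquad\text{and}\qquad\|\phi(\xi)\|^2=m\ \text{ for all }\xi .
\end{equation}
Define the target and its estimator by
\[
v=\EE_\mu[\phi(\xi)y(\xi)],\qquad
\widehat v=\frac1{2\gamma T}\sum_{t=1}^Tz_t\,\phi(\xi_t).
\]

\begin{lemma}\label{lem:aggregate}
If $T=\lceil m/\gamma^3\rceil$ and one of the requirements of Theorem \ref{thm:bias} is met, then $\EE\|\widehat v-v\|^2\le C\sqrt\gamma$.
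\end{lemma}

\section{Accuracy of Estimation}\label{sec:accuracy}

\subsection{Average Error for a List of Observables}

Requirement (a) gives an estimator for a list of length $m$ that uses $O(\sqrt m)$ copies. Taking it as the pilot in (c) lowers the exponent to nearly $1/3$, a second application lowers it to nearly $2/7$, and so on.

\begin{theorem}\label{thm:list}
Fix $\alpha>1/4$ and $\eta>0$. For any list of length $m$ satisfying Condition \ref{con:family}, there is an algorithm that uses $O_{\alpha,\eta}(m^\alpha)$ copies of $\sigma$, runs in time $\poly(\Gamma,m)$, and returns $\widehat y\in[-1,1]^m$ with
\[
\EE\,\frac1m\sum_{j=1}^m\bigl(\widehat y_j-y(j)\bigr)^2\le\eta .
\]
\end{theorem}

\subsection{Prediction of Random Measurements}

We now use Theorem \ref{thm:list} as the pilot in (b). The support of $\mu$ may be exponentially large.

\begin{theorem}\label{thm:predict}
Fix $\kappa,\eta>0$. Let $\mu$ be a distribution over measurements $E_\xi$ as in Condition \ref{con:circuit}, which can be sampled in time $\poly(q,G)$. For every $T$, there is an algorithm that takes $O_{\kappa,\eta}(q^{1/4+\kappa})$ copies of $\rho$ and then receives independent draws $\xi_1,\ldots,\xi_T$ from $\mu$, one at a time. It answers each draw before seeing the next, and its answers $a_t$ satisfy
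\[
\EE\bigl(a_t-\Tr(E_{\xi_t}\rho)\bigr)^2\le\eta\qquad\text{for every }t\le T.
\]
The total running time is $\poly(q,G,T)$.
\end{theorem}

\begin{remark}
The number of copies does not depend on $T$. This is a computationally efficient counterpart of the learning theorem of \cite{Aar07}, with a quantum memory in place of a classical hypothesis.
\end{remark}

\subsection{Uniform Error}

An average error bound can miss a few badly estimated coordinates. To remove them we need a bound relative to the total second moment, which is small when few coordinates are active.

\begin{lemma}\label{lem:relative}
Fix $\kappa,\eta>0$. Let $X_1,\ldots,X_M$ be a list on $p$ qubits satisfying Condition \ref{con:family}, and put $x_j=\Tr\sigma X_j$. Suppose that $\sum_j\Tr\sigma X_j^2\le V$ for a known $V>0$. There is an algorithm that uses $O_{\kappa,\eta}(p^{1/4+\kappa})$ copies of $\sigma$, runs in time $\poly(\Gamma,M,1+1/V)$, and returns $\widehat x$ with $\EE\|\widehat x-x\|^2\le\eta V$.
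\end{lemma}

We apply the lemma to thresholded residuals. Set
\[
R=\lceil\log_4(4M/\eps^2)\rceil,\qquad
\lambda=\frac{\eps}{2R},\qquad
B=\Bigl\lceil\frac{\log(8M/\eps^2)}{2\lambda^2}\Bigr\rceil,\qquad
\sigma=\rho^{\otimes B}.
\]
Let $Z_j$ be the fraction of ones obtained by running the circuit for $E_j$ on each of $B$ copies. Let $\{N_{j,i}\}_{i=0}^B$ be the measurement operators of the events $Z_j=i/B$.

Start from $a=0\in\RR^M$. In round $r=0,\ldots,R-1$, define
\begin{equation}\label{eq:X}
X_j=\sum_{i=0}^BS_{(r+1)\lambda}(i/B-a_j)\,N_{j,i}.
\end{equation}
Estimate the vector $x$ of their means by $\widehat x$, using fresh copies and Lemma \ref{lem:relative} with $V=2M4^{-r}$. The confidence is amplified by repetition, as described in the proof. Then replace each $a_j$ by the point of $[0,1]$ nearest to $a_j+\widehat x_j$.

\begin{theorem}\label{thm:main}
Fix $\kappa\in(0,1/12]$ and assume Condition \ref{con:circuit}. Let $\eps,\delta\in(0,1/2]$ and $\Lambda=\log(2M/\eps)$. For every state $\rho$, the final vector $a$ satisfies
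\[
\PP\Bigl(\max_{1\le j\le M}|a_j-\Tr(E_j\rho)|\le\eps\Bigr)\ge1-\delta .
\]
The algorithm runs in time $\poly(M,q,G,1/\eps,\log(1/\delta))$, and the number of copies of $\rho$ that it uses is
\[
O_\kappa\Bigl((q/\eps^2)^{1/4+\kappa}\,\eps^{-2}\,\Lambda^5\log(\Lambda/\delta)\Bigr).
\]
\end{theorem}

\begin{remark}
For fixed $\eps$ and $\delta$, and $M$ polynomial in $q$, the bound is $q^{1/4+\kappa}$ up to logarithms, whatever the degree of the polynomial. It improves on $\sqrt M$ once $M$ exceeds $q^{1/2+2\kappa}$ by a polylogarithmic factor.
\end{remark}

\section{Discussion}\label{sec:discussion}

Shadow tomography of arbitrary efficiently implementable measurements does not require a classical model of the state. A random sample of observables, estimated once, is enough to keep a few copies informative through a long sequence of measurements. The result is a polynomial time algorithm whose copy complexity is polylogarithmic in the number of measurements and close to the fourth root of the number of qubits.

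The guarantee has three limitations. First, the number of copies still depends on $q$, unlike the inefficient protocols of \cite{JHL26,GPSTW26}. We do not know whether a polynomial time algorithm can avoid this, and we prove no lower bound. The exponent $1/4$ comes from the factor $U^2$ in Theorem \ref{thm:bias}(c), so a smaller power of $U$ there would lower it. Second, the dependence on accuracy is $\eps^{-5/2-2\kappa}$ rather than $\eps^{-2}$. Third, the algorithm makes joint measurements on many copies, and we have not optimized its constants or the degree of its running time.

\section{Proofs}\label{sec:proofs}

We use two elementary inequalities. If $\psi$ is a unit vector, $P$ is a projection and $Z$ is Hermitian, then
\begin{equation}\label{eq:gentle}
\bigl|\langle\psi|Z|\psi\rangle-\langle\psi|PZP|\psi\rangle\bigr|\le2\|Z\|\,\|(I-P)\psi\| .
\end{equation}
If $\phi$ satisfies \eqref{eq:phi} and $e$ is a real function on $\Xi$, then
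\begin{equation}\label{eq:bessel}
\|\EE_\mu[\phi\,e]\|^2\le\EE_\mu e^2 .
\end{equation}
The latter follows by applying the Cauchy--Schwarz inequality to $\EE_\mu[(w^T\phi)e]$ for unit vectors $w$.

\subsection{Proofs for Section \ref{sec:cap}}

Let $\Omega_t$ be the joint state of the blocks just before step $t$, conditional on $\mathcal F_{t-1}$. Let $\tau_t$ be the average of its $n$ single block marginals, and let $\bar\tau_t$ be the expectation of $\tau_t$ given the pilot data.

Summing over the outcome $z_t$ gives the channel
\[
\Omega\mapsto\sum_\pm K_\pm\Omega K_\pm=\frac12\sum_\pm e^{\pm i\theta Q_t}\,\Omega\,e^{\mp i\theta Q_t}.
\]
The unitaries on the right factor over blocks, and $\xi_t$ is independent of the past. Hence $\bar\tau_1=\omega$ and $\bar\tau_{t+1}=\EE_{\xi_t}\Phi_t(\bar\tau_t)$, where
\begin{equation}\label{eq:channel}
\Phi_t(\tau)=\frac12\sum_\pm e^{\pm i\theta F_t}\tau e^{\mp i\theta F_t}
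=\cos(\theta F_t)\tau\cos(\theta F_t)+\sin(\theta F_t)\tau\sin(\theta F_t).
\end{equation}
The terms of first order in $\theta$ cancel, and $\|[F_t,[F_t,\tau]]\|_1\le4$ for every state $\tau$. Taylor's formula therefore gives
\begin{equation}\label{eq:weak}
\tfrac12\|\bar\tau_{t+1}-\bar\tau_t\|_1\le\theta^2 .
\end{equation}

The first lemma shows that the blocks stay below the cap. Let $P_u$ be the spectral projection of $\hH$ onto $[0,c_u]$, and put $\pi_0=\Tr\omega(I-P_0)$.

\begin{lemma}\label{lem:cap}
If step $t$ lies in epoch $u$, then
\[
\Tr\bar\tau_t(I-P_{u-1})\le\pi_0+\gamma
\qquad\text{and}\qquad
\Tr\bar\tau_t\hH\le2\sqrt\gamma+4\pi_0 .
\]
\end{lemma}

\begin{proof}
In epoch $u$ we have $F_t=P_uF_tP_u$, so $F_t$ commutes with $P_u$. By \eqref{eq:channel}, the quantity $\Tr\bar\tau_t(I-P_u)$ is constant during that epoch. Since $P_{u-1}\preceq P_u$, induction on $u$ gives two facts: $\Tr\bar\tau_t(I-P_{u-1})\le\pi_0$ at the start of epoch $u$, and $\Tr\bar\tau_t(I-P_u)\le\pi_0$ throughout it.

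The first claim follows from the first fact, \eqref{eq:weak} and $\ell\theta^2\le\gamma$. The second follows from the second fact and $\hH\preceq c_u+4(I-P_u)$.
\end{proof}

The next lemma provides the subspace needed for requirement (c). Fix a purification $|\omega\rangle$ of $\omega$, and let all operators act trivially on the purifying system. Define
\[
\mathcal W_L=\operatorname{span}\bigl\{A_{\zeta_1}\cdots A_{\zeta_i}|\omega\rangle:\ 0\le i\le L,\ \zeta_1,\ldots,\zeta_i\in\Xi\bigr\}.
\]
This space has dimension at most $(|\Xi|+1)^L$, and it does not depend on the pilot data. Let $\Pi_L$ be the projection onto it.

\begin{lemma}\label{lem:subspace}
There is a deterministic $L=O_\gamma(U^2\log(2T))$ with the following property. For all pilot data, all $t\le T$ and all $\xi_1,\ldots,\xi_{t-1}$, the state $\Phi_{t-1}\circ\cdots\circ\Phi_1(\omega)$ has a purification $\Psi$ with $\|(I-\Pi_L\otimes I)\Psi\|\le2\gamma$.
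\end{lemma}

\begin{proof}
For a Hermitian contraction $F$ and a complex number $w$, put
\[
W(F,w)=\cos(w\theta F)\otimes|0\rangle+\sin(w\theta F)\otimes|1\rangle .
\]
This map appends one qubit. By \eqref{eq:channel}, the vector $\Psi=W(F_{t-1},1)\cdots W(F_1,1)|\omega\rangle$ purifies the stated state.

Let $\tilde F_s$ be defined as in \eqref{eq:F} with $\tilde g_u$ in place of $g_u$. It is a Hermitian contraction, and $\|F_s-\tilde F_s\|\le2\beta$. Set
\[
\tilde\Psi(w)=W(\tilde F_{t-1},w)\cdots W(\tilde F_1,w)|\omega\rangle .
\]
Since $W(F,1)=e^{-i\theta F\otimes\mathsf Y}(I\otimes|0\rangle)$, we have $\|\Psi-\tilde\Psi(1)\|\le2T\theta\beta\le\gamma$.

The function $\tilde\Psi$ is entire. For $x\in[-1,1]$,
\[
|\cos(w\theta x)|^2+|\sin(w\theta x)|^2=\cosh(2\theta x\operatorname{Im}w)\le e^{2\theta^2|w|^2}.
\]
Thus $\|W(\tilde F_s,w)\|\le e^{4\theta^2}$ on the circle $|w|=2$. As $T\theta^2\le U\gamma\le U/4$, it follows that $\|\tilde\Psi(w)\|\le e^U$ on this circle. By Cauchy's estimate, the Taylor coefficient of $w^i$ has norm at most $e^U2^{-i}$. The Taylor polynomial of degree $i_0=2U+\lceil\log_2(1/\gamma)\rceil$, evaluated at $w=1$, is therefore within $\gamma$ of $\tilde\Psi(1)$.

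The coefficient of $w^i$ is a linear combination of products of $i$ operators $\tilde F_s$ applied to $|\omega\rangle$, tensored with states of the appended qubits. Let $D=O_\gamma(U\log(2T))$ bound the degrees of the $\tilde g_u$. The operator $\hH$ is a polynomial of degree two in the $A_\zeta$, so each $\tilde F_s$ is a noncommutative polynomial of degree at most $4D+1$ in them. The pilot data affect only its coefficients. Hence the Taylor polynomial lies in the range of $\Pi_L\otimes I$ for $L=i_0(4D+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bias}]
We have $K_+^2-K_-^2=\sin(2\theta Q_t)$ and $\|2\theta Q_t\|\le2\gamma$. Also $2\theta\Tr\Omega_tQ_t=2\gamma\Tr\tau_tF_t$. The inequality $|\sin x-x|\le|x|^3/6$ then gives
\[
\Bigl|\frac{1}{2\gamma}\EE[z_t\mid\mathcal F_{t-1},\xi_t]-\Tr\tau_tF_t\Bigr|\le\gamma^2 .
\]
Using \eqref{eq:energy} and the independence of $\xi_t$ and $\tau_t$, we obtain
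\begin{equation}\label{eq:three}
\EE\,e_t(\xi_t)^2\le3\gamma^4+3\,\EE\bigl(\Tr\tau_t(F_t-A_{\xi_t})\bigr)^2+3\,\EE\Tr\bar\tau_tH .
\end{equation}

Under (a), the middle term vanishes. By \eqref{eq:weak}, $\Tr\bar\tau_tH\le\Tr\omega H+4\ell\theta^2\le5\gamma$, which proves this case.

Now assume (b) or (c), and let $u$ be the epoch of step $t$. Introduce
\[
H_0=\frac1k\sum_{i=1}^k\bigl(A_{\xi_i'}-y(\xi_i')\bigr)^2 .
\]
For a Hermitian $A$ and real $s,s'$ we have $(A-s)^2\preceq2(A-s')^2+2(s-s')^2$. Consequently
\begin{equation}\label{eq:compare}
\hH\preceq2H_0+2\Delta,\qquad H_0\preceq2\hH+2\Delta .
\end{equation}
Since $\Tr\omega H_0\le\gamma$, Markov's inequality and Condition \ref{con:pilot} give
\[
\EE\pi_0\le\gamma^{-1/2}\,\EE\Tr\omega\hH\le4\sqrt\gamma .
\]

Because $g_u(\hH)P_{u-1}=P_{u-1}$, we have $P_{u-1}(F_t-A_{\xi_t})P_{u-1}=0$. Applying \eqref{eq:gentle} to a purification of $\tau_t$ yields
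\[
\bigl(\Tr\tau_t(F_t-A_{\xi_t})\bigr)^2\le16\Tr\tau_t(I-P_{u-1}).
\]
By Lemma \ref{lem:cap}, the middle term of \eqref{eq:three} is at most $C\sqrt\gamma$. By the same lemma and \eqref{eq:compare},
\[
\EE\Tr\bar\tau_tH_0\le2\bigl(2\sqrt\gamma+4\,\EE\pi_0\bigr)+2\gamma\le C\sqrt\gamma .
\]

It remains to bound $\EE\Tr\bar\tau_t(H-H_0)$. The operator $H-H_0$ is an average of $k$ independent, centered Hermitian matrices of norm at most $4$. Let $\Pi$ be a deterministic projection of rank $d_0$, and suppose that $k\ge128\gamma^{-1}\log(d_0/\gamma)$. By Lemma \ref{lem:tropp}, the largest eigenvalue of $\Pi(H-H_0)\Pi$ exceeds $\sqrt\gamma$ with probability at most $\gamma$. Its positive part, which we call $\lambda_\Pi$, is at most $4$. Hence
\begin{equation}\label{eq:uniform}
\EE\lambda_\Pi\le\sqrt\gamma+4\gamma .
\end{equation}

Under (b), take $\Pi$ to be the identity on one block, so that $d_0=2^{bp}$. Then $\Tr\bar\tau_t(H-H_0)\le\lambda_\Pi$.

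Under (c), take $\Pi=\Pi_L$ from Lemma \ref{lem:subspace}, so that $\log d_0=O_\gamma(U^2\log(2T)\log(2|\Xi|))$. By that lemma and \eqref{eq:gentle}, every purification $\Psi$ that it provides satisfies $\langle\Psi|H-H_0|\Psi\rangle\le\lambda_\Pi+16\gamma$. Averaging over $\xi_1,\ldots,\xi_{t-1}$ gives the same bound for $\Tr\bar\tau_t(H-H_0)$.

In both cases the requirement on $k$ makes \eqref{eq:uniform} valid, once $C_\gamma$ is large enough. Thus $\EE\Tr\bar\tau_tH\le C\sqrt\gamma$, and \eqref{eq:three} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:implement}]
Replacing $g_u$ by $\tilde g_u$ changes the unitary at each step by at most $2n\theta\beta$ in norm. The total change is at most $2T\gamma\beta=2\gamma^5\le\gamma^4/2$.

By Lemma \ref{lem:block}, linear combinations and products give block encodings of $A_\xi$ and $\hH/4$ with normalization one. The polynomial $x\mapsto\tilde g_u(4x)$ is bounded by one on $[-1,1]$ and has degree $O_\gamma(T\log(2T))$. The same lemma therefore gives block encodings of $\tilde g_u(\hH)$ and $\tilde F_t$ with constant normalization, and then a circuit for $\exp(-i\theta\tilde F_t\otimes\mathsf Y)$. Applying this circuit to each block in turn, with a common ancilla for $\mathsf Y$, performs step $t$.

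These constructions are nested a bounded number of times. All their errors can thus be made to sum to at most $\gamma^4/2$ in time $\poly(\Gamma,k,n,T)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:aggregate}]
Put $v_t=z_t\phi(\xi_t)/(2\gamma)$. Then $\|v_t\|^2=m/(4\gamma^2)$ and
\[
\EE[v_t\mid\mathcal F_{t-1}]=v+\EE_\mu[\phi\,e_t].
\]
The differences $v_t-\EE[v_t\mid\mathcal F_{t-1}]$ are orthogonal. By \eqref{eq:bessel} and Theorem \ref{thm:bias},
\[
\EE\|\widehat v-v\|^2\le\frac{2m}{4\gamma^2T}+\frac2T\sum_{t=1}^T\EE\,e_t(\xi_t)^2\le C\sqrt\gamma .\qedhere
\]
\end{proof}

\subsection{Proofs for Section \ref{sec:accuracy}}

\begin{proof}[Proof of Theorem \ref{thm:list}]
Call an exponent $\alpha$ \emph{attainable} if the conclusion of the theorem holds for it and for every $\eta>0$. Any exponent larger than an attainable one is attainable.

For a list, let $\phi(j)$ be $\sqrt m$ times the $j$th coordinate vector. Then \eqref{eq:phi} holds and $v_j=y(j)/\sqrt m$. Take $T=\lceil m/\gamma^3\rceil$, and let $\widehat y_j$ be the point of $[-1,1]$ nearest to $\sqrt m\,\widehat v_j$. The average squared error is at most $\|\widehat v-v\|^2$ and is also at most $4$. Whenever Theorem \ref{thm:bias} applies, Lemmas \ref{lem:implement} and \ref{lem:aggregate} bound its expectation by $C\sqrt\gamma+4\gamma^4$. We choose $\gamma$, depending only on $\eta$, so that this is at most $\eta$.

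With $n=\lceil\sqrt{\gamma T}\,\rceil$, requirement (a) is met. Hence $1/2$ is attainable.

Now let $\alpha$ be attainable, and let
\[
\frac{2\alpha}{4\alpha+1}<\alpha'\le\frac12 .
\]
Take $n=\lceil m^{\alpha'}\rceil$. Since $\ell\ge n^2$, we have $U\le1+T/n^2=O_\gamma(m^{1-2\alpha'})$. The bound on $k$ in requirement (c) is therefore met by some
\[
k=O_\gamma\bigl(m^{2-4\alpha'}\log^2(2m)\bigr).
\]
As the pilot, apply the algorithm with exponent $\alpha$ and error $\gamma$ to the list $O_{\xi_1'},\ldots,O_{\xi_k'}$. Its guarantee holds for every realization of this list, so Condition \ref{con:pilot} is fulfilled. The pilot uses $O(k^\alpha)$ copies. This is $O(m^{\alpha'})$, because $\alpha(2-4\alpha')<\alpha'$. The working blocks use $nb=O(m^{\alpha'})$ further copies, and the running time is polynomial. Hence $\alpha'$ is attainable.

Define $\alpha_0=1/2$ and $\alpha_{i+1}=2\alpha_i/(4\alpha_i+1)$, so that $1/\alpha_i=4-2^{1-i}$. By induction and continuity, every exponent larger than $\alpha_i$ is attainable. Since $\alpha_i\to1/4$, a fixed $\alpha>1/4$ is reached after a bounded number of steps.
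\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:predict}]
The family $O_\xi=E_\xi$ with $\sigma=\rho$ satisfies Condition \ref{con:family} with $\Gamma=q+G$. To see this, run the circuit, flip a flag qubit if its output is $0$, and undo the circuit.

Take $k=\lceil C_\gamma q\rceil$, and use Theorem \ref{thm:list} with exponent $1/4+\kappa$ and error $\gamma$ as the pilot. Make $n_0=\lceil\gamma^{-3}\rceil$ runs of the procedure with $n=1$ on separate blocks. All runs share the pilot and the draws $\xi_t$. Let $a_t$ be the point of $[0,1]$ nearest to the average of the $n_0$ values $z_t/(2\gamma)$.

Condition on the pilot, on $\xi_1,\ldots,\xi_t$ and on all earlier outcomes. The $n_0$ outcomes at step $t$ are then independent, and the mean of each depends on the other runs in no way. The conditional variance of the average is at most $1/(4\gamma^2n_0)\le\gamma/4$. By convexity and Theorem \ref{thm:bias}(b), its squared conditional bias has expectation at most $C\sqrt\gamma$. Implementation changes the joint law by at most $n_0\gamma^4\le2\gamma$ in total variation. The mean squared error is thus at most $C\sqrt\gamma$, and it suffices to take $\gamma$ small.
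\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:relative}]
Let $\nu=\sqrt{\eta/2}$, and let $\mu$ be uniform on $\Xi=\{-1,1\}^M$. Define
\[
Y_\xi=\frac{\nu}{\sqrt V}\sum_{j=1}^M\xi_jX_j,\qquad O_\xi=\sin Y_\xi,\qquad\phi(\xi)=\xi .
\]
Then \eqref{eq:phi} holds with $m=M$. Since $O_\xi=(e^{iY_\xi}-e^{-iY_\xi})/(2i)$, Lemma \ref{lem:block} shows that this family satisfies Condition \ref{con:family} with a parameter polynomial in $\Gamma$, $M$ and $1+1/V$.

The real matrix $\Sigma_{jj'}=V^{-1}\operatorname{Re}\Tr(\sigma X_jX_{j'})$ is positive semidefinite and has trace at most one. Therefore
\[
\EE_\mu(\xi^T\Sigma\xi)^2=(\Tr\Sigma)^2+2\sum_{j\ne j'}\Sigma_{jj'}^2\le3 .
\]
The inequality $|\sin s-s|\le s^2/2$ holds for all real $s$. Applied to the spectrum of $Y_\xi$, it gives
\[
\Bigl|y(\xi)-\frac{\nu}{\sqrt V}\,\xi^Tx\Bigr|\le\frac12\Tr\sigma Y_\xi^2=\frac{\nu^2}2\,\xi^T\Sigma\xi .
\]
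Since $\EE_\mu[\xi\xi^T]x=x$, inequality \eqref{eq:bessel} yields $\|v-\nu x/\sqrt V\|^2\le3\nu^4/4$.

Run the procedure with $n=1$, $T=\lceil M/\gamma^3\rceil$ and $k=\lceil C_\gamma p\rceil$. Use Theorem \ref{thm:list} with exponent $1/4+\kappa$ and error $\gamma$ as the pilot. Requirement (b) is met, and the number of copies is $O(k^{1/4+\kappa})+b$.

Project $\widehat v$ onto the unit ball, which contains $v$ by \eqref{eq:bessel}. The squared error does not increase and is now at most $4$. For a small enough $\gamma$, depending only on $\eta$, Lemmas \ref{lem:implement} and \ref{lem:aggregate} give $\EE\|\widehat v-v\|^2\le\nu^4/4$. The estimator $\widehat x=\sqrt V\,\widehat v/\nu$ then satisfies
\[
\EE\|\widehat x-x\|^2\le\frac{2V}{\nu^2}\Bigl(\frac{\nu^4}4+\frac{3\nu^4}4\Bigr)=\eta V .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $V_r=M4^{-r}$. Then $V_R\le\eps^2/4$, while $V_r>\eps^2/4$ for $r<R$. We show that, with the required probability, the estimate at the start of round $r$ satisfies
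\begin{equation}\label{eq:invariant}
\sum_{j=1}^MS_{r\lambda}(f_j-a_j)^2\le V_r\qquad(r=0,\ldots,R),
\end{equation}
where $r=R$ refers to the final estimate. This is clear for $r=0$. For $r=R$ it gives $|f_j-a_j|\le R\lambda+\sqrt{V_R}\le\eps$ for all $j$.

Condition on the earlier rounds and assume \eqref{eq:invariant} for some $r<R$. Write $s_{j,i}$ for the coefficient of $N_{j,i}$ in \eqref{eq:X}. These coefficients lie in $[-1,1]$, so $X_j$ is a Hermitian contraction. Moreover,
\[
\sum_is_{j,i}^2N_{j,i}-X_j^2=\sum_i(s_{j,i}-X_j)N_{j,i}(s_{j,i}-X_j)\succeq0 .
\]
Hence $\Tr\sigma X_j^2\le\EE\,S_{(r+1)\lambda}(Z_j-a_j)^2$. On the event $|Z_j-f_j|\le\lambda$, we have
\[
|S_{(r+1)\lambda}(Z_j-a_j)|\le|S_{r\lambda}(f_j-a_j)| .
\]
By Hoeffding's inequality, this event fails with probability at most $2e^{-2B\lambda^2}\le\eps^2/(4M)$. Therefore
\[
\sum_{j=1}^M\Tr\sigma X_j^2\le V_r+\eps^2/4\le2V_r .
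\]
To block encode $X_j$, run the $B$ circuits, compute $Z_j$ reversibly, rotate a flag qubit so that its amplitude on $|0\rangle$ is $S_{(r+1)\lambda}(Z_j-a_j)$, and uncompute. Thus Lemma \ref{lem:relative} applies with $p=qB$, $V=2V_r$ and $\Gamma=\poly(M,q,G,1/\eps)$.

Take $\eta=1/288$ in that lemma. By Markov's inequality, one run is within $\sqrt{V_r}/6$ of $x$ with probability at least $3/4$. Make $O(\log(R/\delta))$ independent runs. With probability at least $1-\delta/R$, more than half of them are this accurate. Let $\widehat x$ be any output that lies within $\sqrt{V_r}/3$ of more than half of the outputs, or zero if there is none. On the preceding event such an output exists, and it is within $\sqrt{V_r}/3$ of an accurate one. Hence
\[
\|\widehat x-x\|^2\le V_r/4=V_{r+1}.
\]

Finally, $\EE Z_j=f_j$ and $|s-S_h(s)|\le h$ for all $s$, so
\[
|f_j-a_j-x_j|=\bigl|\EE\bigl[(Z_j-a_j)-S_{(r+1)\lambda}(Z_j-a_j)\bigr]\bigr|\le(r+1)\lambda .
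\]
The updated estimate $a_j'$ therefore satisfies $|f_j-a_j'|\le(r+1)\lambda+|\widehat x_j-x_j|$. This gives \eqref{eq:invariant} for $r+1$. A union bound over the $R$ rounds proves the accuracy claim.

Each copy of $\sigma$ consists of $B$ copies of $\rho$. The total number of copies of $\rho$ is thus
\[
O_\kappa\bigl(R\log(R/\delta)\cdot B\,(qB)^{1/4+\kappa}\bigr).
\]
We have $R=O(\Lambda)$ and $B=O(\Lambda^3/\eps^2)$. The resulting power of $\Lambda$ is $19/4+3\kappa\le5$, which gives the stated bound. Since $1/V_r<4/\eps^2$ in every round, the running time is polynomial as claimed.
\end{proof}

\appendix

\section{Auxiliary Lemmas}

\begin{lemma}[{\cite[Theorem 1.3]{Tro12}}]\label{lem:tropp}
Let $Z_1,\ldots,Z_k$ be independent, centered Hermitian matrices of dimension $d_0$ with $\|Z_i\|\le K$. For every $s>0$,
\[
\PP\Bigl(\lambda_{\max}\Bigl(\frac1k\sum_{i=1}^kZ_i\Bigr)\ge s\Bigr)\le d_0\exp\Bigl(-\frac{ks^2}{8K^2}\Bigr).
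\]
\end{lemma}

\begin{lemma}[{\cite[Lemma 25 of the full version]{GSLW19}}]\label{lem:sign}
For $h>0$ and $\beta\in(0,1/2)$, there is an efficiently computable real polynomial $P$ of degree $O(h^{-1}\log(1/\beta))$ such that $|P|\le1$ on $[-2,2]$ and $|P(x)-\sign(x)|\le\beta$ for $h\le|x|\le2$.
\end{lemma}

In Section \ref{sec:cap} we take $h=\sqrt\gamma/(8U)$ and
\[
\tilde g_u(x)=\frac12-\frac12\,P\Bigl(\frac x4-\frac{c_{u-1}+c_u}{8}\Bigr).
\]

\begin{lemma}[{\cite[Sections 4 and 5 of the full version]{GSLW19}}]\label{lem:block}
Given block encodings of matrices $A_i$ with normalizations $a_i$, one can construct block encodings of the following.
\begin{itemize}
\item[(i)] A linear combination $\sum_iw_iA_i$, with normalization $\sum_i|w_i|a_i$.
\item[(ii)] The product $A_1A_2$, with normalization $a_1a_2$.
\item[(iii)] The matrix $P(A_1/a_1)$, with normalization two, if $A_1$ is Hermitian and $P$ is a real polynomial with $|P|\le1$ on $[-1,1]$.
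\item[(iv)] The unitary $e^{isA_1}$, with normalization one, if $A_1$ is Hermitian and $s$ is real.
\end{itemize}
For output error $\beta$, the time and the number of calls to the given encodings, their inverses and their controlled versions are polynomial in $1/\beta$, the number of qubits, the number of terms, the normalizations, the weights, the degree and $|s|$. It suffices that the errors of the given encodings are inverse polynomial in the same quantities.
\end{lemma}

\end{document}
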